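# A short proof of triple junction regularity for Brakke flows, without a slicing hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stuvard and Tonegawa proved that a forced Brakke flow close to a static triple junction is a $C^{1,\alpha}$ triple junction, provided its one-dimensional slices satisfy a structural hypothesis. We give a much shorter proof, which does not need that hypothesis. Their non-concentration estimates are replaced by an absorption argument for a Hölder-type excess that is finite by definition.

## 1. Introduction

### Setting

Fix $1\le k<n$ and a $(k-1)$-dimensional subspace $\mathbf S\subset\mathbb R^n$. Write $X=x+y$ with $x\in\mathbf S^\perp$ and $y\in\mathbf S$. Let $w_1,w_2,w_3\in\mathbf S^\perp$ be unit vectors with sum zero, and put
$$\mathbf P_i=\{\rho w_i+y:\rho\in\mathbb R,\ y\in \mathbf S\},\qquad \mathbf H_i=\mathbf P_i\cap\{\rho\ge0\},\qquad \mathbf C=\mathbf H_1\cup\mathbf H_2\cup\mathbf H_3 .$$
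A *junction* is a set $\mathbf Y=O\mathbf C$ with $O\in \mathrm O(n)$. Its *spine* is $O\mathbf S$.

Open balls are denoted by $U_r(X)$. For $z=(X,t)$, let $|z|=\max\{|X|,|t|^{1/2}\}$ and $Q_r(z)=U_r(X)\times(t-r^2,t]$. The centre is omitted when it is $0$.

Fix $E_1\ge1$, $p\in[2,\infty)$ and $q\in(2,\infty)$ with $\alpha:=1-k/p-2/q>0$. A *flow* in $U\times I$ is a family of $k$-varifolds $V_t$ in $U$, together with a vector field $u$, satisfying the following. We write $dm=d\|V_t\|\,dt$.

- **(A1)** For a.e. $t$, $V_t$ is integral and $\delta V_t=-h\|V_t\|$, with $h\in L^2_{\rm loc}(m)$.
- **(A2)** $\|V_t\|(U_r(X))\le E_1\omega_kr^k$ whenever $U_r(X)\subset U$ and $t\in I$.
- **(A3)** $\|u\|_{L^{p,q}}:=\big(\int(\int|u|^p\,d\|V_t\|)^{q/p}dt\big)^{1/q}<\infty$.
- **(A4)** For all $t_1<t_2$ and all $C^1$ functions $\phi\ge0$ with compact spatial support,
$$\int\phi\,d\|V_t\|\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int(\nabla\phi-\phi h)\cdot(h+u^\perp)+\partial_t\phi\;dm .$$

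For $K\subset\mathbb R^n$, define the scale-invariant quantities
$$\mu_{z,r}(K)=\Big(r^{-k-4}\int_{Q_r(z)}\operatorname{dist}(\cdot,K)^2\,dm\Big)^{1/2},\qquad \|u\|_{z,r}=r^\alpha\|u\|_{L^{p,q}(Q_r(z))}.$$
We drop the subscripts for $Q_1$. Finally, let
$$\|f\|_{1,\alpha}=\sup(|f|+|\nabla f|)+\sup\frac{|\nabla f(z)-\nabla f(z')|}{|z-z'|^\alpha}+\sup\frac{|f(X,t)-f(X,t')|}{|t-t'|^{(1+\alpha)/2}} .$$

We state the theorem at unit scale. The version in $Q_R$ follows by parabolic rescaling.

**Theorem 1.** *Let $\nu\in(0,1]$. There are $\varepsilon,C>0$, depending only on $n,k,p,q,E_1,\nu$, with the following property. Consider a flow in $Q_1$ for which $t\mapsto\|V_t\|$ is left-continuous, and suppose that*
$$E:=\max\{\mu(\mathbf C),\|u\|\}<\varepsilon,\qquad \|V_{-9/10}\|(\overline U_{1/2})\le(3-\nu)\,\omega_k2^{-k},$$
$$\operatorname{spt}\|V_0\|\cap\overline U_{1/24}(w_i/2)\ne\emptyset\quad(i=1,2,3).$$
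*Then there are maps $\xi:(\mathbf S\cap U_{1/2})\times[-\frac12,0]\to\mathbf S^\perp$ and $f_i:\Omega_i\to\mathbf P_i^\perp$, where*
$$\Omega_i=\{(\rho w_i+y,t)\in(\mathbf P_i\cap U_{1/2})\times[-\tfrac12,0]:\ \rho>\xi(y,t)\cdot w_i\},$$
*such that $\|\xi\|_{1,\alpha}+\|f_i\|_{1,\alpha}\le CE$ and, for every $t\in[-\frac12,0]$,*
$$\operatorname{sing}V_t=\operatorname{graph}\xi(\cdot,t),\qquad \operatorname{spt}\|V_t\|=\operatorname{graph}\xi(\cdot,t)\cup\bigcup_i\operatorname{graph}f_i(\cdot,t)\qquad\text{in }U_{1/2}.$$
*At each point of $\operatorname{graph}\xi$ the backward tangent flow is a unique static junction, and the rescalings by $r$ approach it at rate $CEr^\alpha$.*

Here $\operatorname{sing}V_t$ is the set of points of $\operatorname{spt}\|V_t\|$ near which the support is not an embedded $C^1$ $k$-manifold.

### Previous results and what is new

Triple junction regularity is due to Taylor [Ta] for soap films and to Simon [S1] for stationary varifolds. Tonegawa and Wickramasekera [TW] proved it for Brakke flows with $k=1$, $n=2$. Schulze and White [SW] treated smooth flows with triple edges and a class of weak flows that includes those obtained by elliptic regularization.

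The best result I know for general Brakke flows is the main theorem of Stuvard and Tonegawa [ST]. It is Theorem 1 with $\nu=1$, under an additional hypothesis (A6). That hypothesis bounds from below, at all scales, the length and second moment of the slices orthogonal to the spine. They verify (A6) for cluster flows and for flows of currents mod 3, and they ask whether it can be removed. I know of no other proof of their theorem.

Two things are new here.

1. **The proof is simpler.** It omits the technical core of [ST], their Section 5. There is no Hardt–Simon type inequality, no excess bound for the mean curvature or the tilt, and no Gaussian non-concentration estimate. The covering estimates of their Section 3 are not needed either. Beyond the standard facts in §2, Brakke's inequality is tested once.
2. **Hypothesis (A6) is removed.** This answers their question.

No result of [ST], [TW], [SW] or [S1] is used.

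### Outline and credit

A compactness argument shows that the flow is close to some junction at every scale, around every point of density at least $3/2$ (§3). We then measure the distance to a fixed junction by a Hölder-type excess $H$, for which trivially $H\le1$.

If $H\le\eta\ll1$, the flow consists of three graphs down to distance $\eta^2$ from the singular set. The rest has mass $O(\eta^2)$, so Brakke's inequality can be linearized directly (§4). Solutions of the linear problem are smooth. Hence the Hölder bound improves itself, and absorption bounds $H$ by the $L^2$ excess (§5). Iteration finishes the proof (§6).

The blow-up scheme, the no-hole property and the reflection argument come from [S1], and in parabolic form from [TW, ST]. The test function in §4 is a variant of one in [ST]. Dimension reduction follows Federer, Almgren and White [W1]. Estimating a weighted supremum that is finite a priori is a familiar device; see [S2, W2]. Sup-norm flatness is used for Brakke's theorem in [DGS].

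## 2. Standard tools

Constants $C,c$ depend only on $n,k,p,q,E_1$. Other dependences are shown by subscripts.

Let $N_i$ be the orthogonal projection onto $\mathbf P_i^\perp$. We often use the elementary facts
$$\operatorname{dist}(\rho w_i+y+v,\mathbf C)=|N_iv|\ \ \text{ if }|v|\le\rho/2,\qquad \sum_i|N_i(x+y)|^2\ge\tfrac32|x|^2. \tag{1}$$

Let $\mathcal M=\operatorname{spt}m$, with time slices $\mathcal M_t$. Put $G_{X,r}=(4\pi r^2)^{-k/2}e^{-|\cdot-X|^2/4r^2}$. The *entropy* of a flow in $U\times I$ is the supremum of $\int_UG_{X,r}\,d\|V_t\|$ over $X\in U$, $r>0$ and $t\in I$. It is scale invariant, and it does not increase under restriction or passage to limits.

Let $\mathcal P$ be the $(k+1)$-dimensional Hausdorff content for the metric $|z-z'|$. The projection $\pi(x+y,t)=(y,t)$ is 1-Lipschitz. Hence $\mathcal P(A)>0$ whenever $\pi(A)$ has interior points in $\mathbf S\times\mathbb R$.

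**(F1) Monotonicity** ([H]; [KT, §6]). Fix a cutoff $\chi\in C_c^\infty(U_1;[0,1])$ equal to $1$ on $U_{19/20}$. For a flow in $Q_1$ and $|X|\le\frac9{10}$,
$$\int\chi G_{X,r}\,d\|V_t\|\le\int\chi G_{X,\sqrt{r^2+s^2}}\,d\|V_{t-s^2}\|+C(s^2+s^{2\alpha}\|u\|^2).$$
We use the usual consequences. The Gaussian density $\Theta(z)$ exists everywhere and is upper semicontinuous. It is at least $1$ on $\mathcal M$ and zero elsewhere. Also $\operatorname{spt}\|V_t\|\subset\mathcal M_t$, and
$$m(Q_r(z))\ge cr^{k+2}\qquad\text{if }z\in\mathcal M\text{ and }\|u\|_{z,r}\le1. \tag{2}$$
By (2), small $L^2$ distance from a set implies small uniform distance in any smaller cylinder. We write
$$\Sigma=\{\Theta\ge3/2\},$$
and we call $z$ *regular* if $\Theta(z)=1$.

**(F2) Compactness** ([I, §7]; [To, Ch. 3]). A sequence of flows whose forcing tends to zero locally in $L^{p,q}$ has a subsequence with $\|V^j_t\|\to\|V_t\|$ for all $t$. The limit $V$ is a flow with $u=0$. By (F1), $\limsup\Theta_j(z_j)\le\Theta(z)$ when $z_j\to z$.

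The proof for unforced flows applies unchanged: (A4) bounds $h_j$ in $L^2_{\rm loc}$, so the terms containing $u_j$ tend to zero.

**(F3) Constancy.** Suppose that an unforced flow in $Q_r$ is carried by a junction or a $k$-dimensional subspace $K$. Then $V_t$ is an integer multiple of $K$ for a.e. $t$, and $\|V_t\|$ is nonincreasing in $t$.

Indeed, $h$ is normal [B, Ch. 5], so the multiplicity is constant on each face. For a junction, $\delta V_t\ll\|V_t\|$ forces the three multiplicities to agree. Thus $h=0$, and (A4) gives the monotonicity.

**(F4) Cone splitting** ([W1, §8]). Consider an unforced flow in $\mathbb R^n\times(-\infty,0]$ or $\mathbb R^n\times\mathbb R$ whose entropy equals $\lambda:=\Theta(0)\in[1,2)$. Tangent flows at points of density $\lambda$ have this property. If $Z=\{\Theta=\lambda\}$ satisfies $\mathcal P(Z)>0$, then for $t<0$ the flow is a static unit-density plane ($\lambda=1$) or junction ($\lambda=3/2$).

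Indeed, the flow is backward self-similar about every point of $Z$. So for $t<0$ it is invariant under $L=\operatorname{span}\{X:(X,t)\in Z\}$, and it is a static stationary cone unless $Z\subset L\times\{0\}$. Since $\dim L\le k$, the condition $\mathcal P(Z)>0$ forces the static case with $\dim L\ge k-1$. The cone then consists of $2\lambda<4$ half-planes whose conormals sum to zero.

**(F5) Brakke's regularity theorem** ([B, KT]; up to the final time, [ST0, Theorem 2.2]). Let $T$ denote a $k$-dimensional subspace and also the projection onto it. Let $\varphi\ge0$ be the fixed radial cutoff $\phi^2$ of [ST0], supported in the unit ball. Consider a unit-density flow in $\{|TX|<2R\}\times[-R^2,0]$. Assume that $\mathcal M_0$ meets $\{|TX|<R/2\}$ and that
$$\int\varphi(TX/R)\,d\|V_{-4R^2/5}\|\le\tfrac32R^k\int_T\varphi .$$
Assume also that the scale-invariant $L^2$ distance from $T$ and the scale-invariant norm of $u$ have sufficiently small sum $E$. Then, for $-R^2/4\le t<0$, the sets $\operatorname{spt}\|V_t\|\cap\{|TX|<R/2\}$ form a graph over $T\cap U_{R/2}$ with scale-invariant $C^{1,\alpha}$ norm at most $CE$.

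We use (F5) in the following form.

**Lemma 2.** *Consider a flow in $Q_1$ with entropy at most $7/4$.*

*(a) Suppose that $\mathcal M_0$ meets $U_{1/20}$ and that $E=\mu(T)+\|u\|$ is small enough. Then the part of $\mathcal M\cap Q_{1/2}$ over $(T\times\mathbb R)\cap Q_{1/20}$ is the graph of a function $f$ on that set, with $\|f\|_{1,\alpha}\le CE$. Its points are regular. In this region, $V_t$ is the unit-density varifold of the graph for a.e. $t$.*

*(b) If $(X,t)$ is regular, then $\mathcal M_t$ is a $C^1$ $k$-manifold near $X$.*

*Proof.* (a) By (2), $\mathcal M\cap Q_{1/2}$ lies in a thin slab around $T$. It therefore defines a flow in the cylinder of (F5) with $R=1/10$. The entropy bound gives unit density. By (F2) and (F3), any limit as $E\to0$ satisfies $\|V_t\|\le\mathcal H^k\llcorner T$, so the mass condition holds for small $E$. Thus (F5) applies, and taking closures includes $t=0$.

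A backward tangent flow at a point of the graph is carried by a plane. So $\Theta=1$ there, by (F3) and the entropy bound. Finally, $m$ is the restriction of $d\mathcal H^kdt$ to a subset of the graph. This subset has full measure, by (2) and Lebesgue differentiation.

(b) A tangent flow at $(X,t)$ has $Z=\mathcal M$, and $\mathcal P(\mathcal M)>0$ by (A2). So it is a plane by (F4), and (a) applies at a small scale. ∎

## 3. Closeness to a junction at every scale

A flow is **$\delta$-close to $\mathbf C$ in $Q_1$** if:

1. its entropy in $Q_1$ is at most $7/4$, and $\|u\|\le\delta$;
2. $\operatorname{dist}(\cdot,\mathbf C)\le\delta$ on $\mathcal M\cap Q_1$;
3. $\mathcal M_0$ meets each ball $U_{1/4}(w_i/2)$.

Closeness to a junction $\mathbf Y$ in $Q_r(z)$ is defined by moving $z$ to $0$, rescaling and rotating.

**Lemma 3 (three sheets).** *For $0<\sigma\le\frac1{10}$ there is $\delta_\sigma>0$ with the following property. If a flow is $\delta$-close to $\mathbf C$ in $Q_1$ with $\delta\le\delta_\sigma$, then there are maps*
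$$f_i:\mathcal D_i=\{(\rho w_i+y,t)\in Q_{1-\sigma}:\rho>\sigma/2\}\to\mathbf P_i^\perp,\qquad\|f_i\|_{1,\alpha}\le C_\sigma(\mu(\mathbf C)+\|u\|)\le C_\sigma\delta .$$
*Their graphs consist of regular points and contain $\mathcal M\cap Q_{1-\sigma}\cap\{|x|\ge\sigma\}$.*

*Proof.* Call $(X,t)\in\mathcal D_i$ *occupied* if $X+v\in\mathcal M_t$ for some $v\perp\mathbf P_i$ with $|v|\le\delta$. In that case, by (1), Lemma 2 applies in $Q_{\sigma/10}(X,t)$ with $T=\mathbf P_i$. So all points of $\mathcal D_i\cap Q_{\sigma/200}(X,t)$ are occupied.

By condition 3, some point at time $0$ is occupied. Since $\mathcal D_i$ is convex, all its points are occupied. The local graphs patch together, and condition 2 gives the covering statement. ∎

**Lemma 4 (no holes).** *In Lemma 3, with $\delta_\sigma$ small enough, every $(y,t)\in(\mathbf S\times\mathbb R)\cap Q_{1-4\sigma}$ is the projection of a point of $\Sigma\cap\{|x|<\sigma\}$.*

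*Proof.* We first show that each slice $\{(x+y,t):|x|\le\sigma\}$ contains a point with $\Theta>1$. Suppose not. By Lemmas 2(b) and 3, for a small ball $B\subset\mathbf S$ around $y$, the set
$$\mathcal M_t\cap\{x+y':|x|\le2\sigma,\ y'\in B\}$$
is a $C^1$ $k$-manifold with boundary. It projects properly to $B$, and its boundary covers $B$ exactly three times. This is impossible, because the restriction of a proper map to a boundary has degree zero mod 2.

Now let $W\subset(\mathbf S\times\mathbb R)\cap Q_{1-4\sigma}$ be nonempty and open in $\mathbf S\times\mathbb R$. The set $A=\{z:\pi(z)\in W,\ |x|\le\sigma,\ \Theta(z)>1\}$ projects onto $W$, so $\mathcal P(A)>0$.

Every bounded set has upper $\mathcal P$-density at least $c$ at $\mathcal P$-almost all of its points [F, 2.10.19(2)]. Apply this to the sets $A\cap\{\Theta\ge\lambda\}$ with $\lambda$ rational. We obtain $z\in A$, $\lambda_j\uparrow\Theta(z)$ and $r_j\downarrow0$ such that
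$$\mathcal P\big(\{z':|z'-z|\le r_j,\ \Theta(z')\ge\lambda_j\}\big)\ge cr_j^{k+1}.$$

Take a tangent flow at $z$ along $r_j$, and let $Z$ be as in (F4). By upper semicontinuity, every open cover of $Z$ eventually covers the rescalings of these sets. Hence $\mathcal P(Z)>0$. Since $1<\Theta(z)<2$, (F4) gives $\Theta(z)=3/2$.

Thus $\pi(\Sigma\cap\{|x|\le\sigma\})$ is dense in $(\mathbf S\times\mathbb R)\cap Q_{1-4\sigma}$. It is also relatively closed, and Lemma 3 excludes $|x|=\sigma$. ∎

We use the metric $|\mathbf Y-\mathbf Y'|=\min\{\|O-I\|:O\in\mathrm O(n),\ O\mathbf Y=\mathbf Y'\}\le2$ on junctions.

**Lemma 5 (comparison).** *There is $\delta_0>0$ with the following property. Suppose that a flow is $\delta$-close to $\mathbf C$ in $Q_1$. Suppose that $\mathcal M_0\cap U_{1/2}$ lies within $\delta'$ of $a+\mathbf Y$, where $a$ is orthogonal to the spine of $\mathbf Y$. If $\delta+\delta'\le\delta_0$, then*
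$$|a|+|\mathbf Y-\mathbf C|\le C(\delta+\delta')\le\tfrac1{100},$$
*and condition 3 holds for $\mathbf Y$ in $Q_r(a,0)$ whenever $\frac12\le r\le1$.*

*Proof.* By Lemma 3, the three discs $\mathbf P_i\cap U_{1/10}(w_i/4)$ lie within $\epsilon=\delta+\delta'$ of $a+\mathbf Y$. A nonempty limit of translated junctions is a translated junction or a plane, and $\mathbf C$ is the only such set containing the discs. So for small $\epsilon$, the vector $a$ is small and $\mathbf Y=O\mathbf C$ with $O$ near $I$.

By (1), the affine map $X\mapsto N_iO^{-1}(X-a)$ is bounded by $\epsilon$ on the $i$-th disc. Hence its constant and linear parts on $\mathbf P_i$ are $O(\epsilon)$. By (1) again, $|a|\le C\epsilon$ and $O^{-1}\mathbf S$ is $C\epsilon$-close to $\mathbf S$.

The unit vector $O^{-1}w_i$ is orthogonal to $O^{-1}\mathbf S$, is $C\epsilon$-close to $\mathbf P_i$, and is near $w_i$. So it is $C\epsilon$-close to $w_i$. Gram–Schmidt now gives $|\mathbf Y-\mathbf C|\le C\epsilon$. The last assertion holds because $\mathcal M_0$ passes within $\delta$ of $rw_i/2$. ∎

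A flow is **$\delta$-flat in $Q_r(z)$** if $z\in\Sigma$ and the flow is $\delta$-close to some junction in every cylinder $Q_s(z')\subset Q_r(z)$ with $z'\in\Sigma$.

**Proposition 6.** *Let $\delta>0$. If $\varepsilon$ is small enough, the flow in Theorem 1 is $\delta$-close to $\mathbf C$ in $Q_{9/10}$, and it is $\delta$-flat in $Q_{1/25}(z)$ for every $z\in\Sigma\cap Q_{4/5}$.*

*Proof.* We may assume that $\delta$ is small. Consider flows $V^j$ as in Theorem 1 with $\varepsilon_j\to0$. By (F2), (F3) and the mass hypothesis, a subsequence converges to a flow with $\|V_t\|\le\mathcal H^k\llcorner\mathbf C$ for $t>-9/10$.

Let $(X_j,t_j)\in Q_{9/10}$ with $t_j\to t$, and let $r_j>0$. Apply (F1) from the fixed time $t-s^2$. Since $\mathbf C$ has entropy $3/2$, we get
$$\limsup_j\int\chi G_{X_j,r_j}\,d\|V^j_{t_j}\|\le\tfrac32+Cs^2$$
for all small $s>0$. So $V^j$ has entropy at most $\frac32+o(1)$ in $Q_{9/10}$. By (2) and the hypothesis at $t=0$, it is $o(1)$-close to $\mathbf C$ there.

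Let $z_j\in\Sigma^j\cap Q_{17/20}$. Call $r\le1/25$ *bad* if $V^j$ is not $\delta$-close to any junction in $Q_r(z_j)$. Suppose that bad radii exist for all $j$. By Lemma 3, with $\sigma$ arbitrarily small, the distance from $z_j$ to the spine tends to zero, and so does the supremum of the bad radii.

Choose a bad $r_j\to0$ such that $2r_j$ is not bad. Rescale $Q_{2r_j}(z_j)$ to $Q_1$ and rotate. The new flows are $\delta$-close to $\mathbf C$ in $Q_1$, but to no junction in $Q_{1/2}$.

A subsequence converges to an unforced flow in $\mathbb R^n\times(-\infty,0]$ whose entropy and density at $0$ both equal $3/2$. By Lemma 4 and upper semicontinuity, $\pi(\Sigma)$ has interior points for this limit. By (F4), the limit is a static junction $\mathbf Y$ for $t<0$.

By (2), $\mathcal M^j\cap Q_1$ lies within $o(1)$ of $\mathbf Y$. Lemma 5 then shows that the flows are $\delta$-close to $\mathbf Y$ in $Q_{1/2}$, a contradiction. ∎

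For $z=(X,t)\in\Sigma$, define the **height excess** and the **Hölder excess** by
$$e(z,r,\mathbf Y)=r^{-1}\sup_{\mathcal M\cap Q_r(z)}\operatorname{dist}(\cdot,X+\mathbf Y),$$
$$H(z,r,\mathbf Y)=\sup\big\{(s/r)^{1/4}e(z',s,\mathbf Y):\ z'\in\Sigma,\ Q_s(z')\subset Q_r(z)\big\}.$$
Then $e\le H\le1$, and $e$ is 1-Lipschitz in $\mathbf Y$.

**Lemma 7 (slices).** *There is $\delta_1\in(0,\delta_0/2]$ such that the following hold for a flow that is $\delta_1$-flat in $Q_r(z)$, where $z=(\xi+y,t)$.*

*(a) If $\epsilon=e(z,r,\mathbf Y)+\|u\|_{z,r}\le\delta_1$, the flow is $\epsilon$-close to $\mathbf Y$ in $Q_r(z)$.*

*(b) Let $s_0\ge0$, and suppose that $\epsilon(s):=e(z,s,\mathbf C)+\|u\|_{z,s}\le\delta_1$ for $4s_0<s\le r$. For each $i$ and each $d\in(s_0,r/4]$ there is exactly one $g_i(d)\in\mathbf P_i^\perp$ with $|g_i(d)|\le d/2$ and*
$$\xi+y+dw_i+g_i(d)\in\mathcal M_t .$$
*This point is regular. Both $|g_i(d)|/d$ and the slope of $\mathcal M_t$ over $\mathbf P_i$ at this point are at most $C\epsilon(4d)$. These three arcs contain every $x+y\in\mathcal M_t$ with $2s_0<|x-\xi|\le r/4$.*

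*Proof.* Part (a) follows from Lemma 5. For (b), use (a) and apply Lemma 3 with $\sigma=1/10$ in $Q_{4d}(z)$. The last assertion follows from the height bound at scale $4|x-\xi|$. ∎

## 4. Linearization

**Proposition 8.** *There is $C_0$ such that for each $\theta\in(0,\frac1{20}]$ there is $\delta>0$ with the following property. Suppose that a flow is $\delta$-flat in $Q_r(z)$. Let $\mathbf Y$ be any junction, and put*
$$\eta=H(z,r,\mathbf Y)+\delta^{-1}\|u\|_{z,r}.$$
*Then some junction $\mathbf Y'$ satisfies $|\mathbf Y'-\mathbf Y|\le C_0\eta$ and $e(z,\theta r,\mathbf Y')\le C_0\theta\eta$.*

No smallness of $\eta$ is assumed.

*Proof.* Fix $\theta$, and consider a sequence of such flows with $\delta\to0$ and $\eta>0$. We suppress the index. It suffices to prove the conclusion along a subsequence, with $C_0$ independent of $\theta$ and of the sequence. Normalize so that $z=0$, $r=10$ and $\mathbf Y=\mathbf C$.

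Suppose first that $\eta$ stays away from zero. Let $\mathbf Y'$ be a junction to which the flow is $\delta$-close in $Q_{10}$. Lemma 5 and the boundedness of the metric give $|\mathbf Y'-\mathbf C|\le C(\delta+\eta)$. Also $e(0,10\theta,\mathbf Y')\le\delta/\theta\to0$. This proves the claim in that case.

We may therefore assume that $\eta\to0$. Note that $\|u\|_{0,10}=o(\eta)$.

**Step 1: three graphs and a negligible remainder.** Let $B=\{(y,t):|y|\le1,\ -1\le t\le0\}$. By Lemmas 7(a) and 4, for each $(y,t)\in B$ we can choose a point $(\xi(y,t)+y,t)\in\Sigma$, with $\xi\to0$ uniformly. Since $\Sigma$ is closed, we may take $\xi$ Borel, with $\xi(0,0)=0$.

At each of these points, the definition of $H$ gives
$$\epsilon(s)\le C\eta s^{-1/4}\le C\eta^{1/2}\qquad\text{for }4\eta^2<s\le8.$$
Apply Lemma 7(b) with $s_0=\eta^2$. Put $d=\rho-\xi(y,t)\cdot w_i$. The $i$-th arcs form the graph of $f_i=N_i\xi+g_i$ over
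$$W_i=\{(\rho,y,t):(y,t)\in B,\ \eta^2<d\le2\},$$
and
$$|f_i-N_i\xi|\le C\eta\,d^{3/4},\qquad|\nabla f_i|\le C\eta\,d^{-1/4}. \tag{3}$$
Here $\nabla f_i$ denotes the slope of the tangent plane of $\mathcal M_t$. In particular $\int_{W_i}|\nabla f_i|^2\le C\eta^2$.

The remainder of $\mathcal M\cap\{|x|<1\}$ over $B$ lies in $\{|x-\xi(y,t)|\le2\eta^2\}$. If $|y-y'|\le\eta^2$, then $|\xi(y,t)-\xi(y',t)|\le\eta^2$. Otherwise, Lemma 3 around one of these two points of $\Sigma$, at scale $4|\xi(y,t)-\xi(y',t)|$, would make the other regular. So at each time the remainder is covered by $C\eta^{-2(k-1)}$ balls of radius $C\eta^2$. By (A2),
$$m(\text{remainder})\le C\eta^2. \tag{4}$$

Lemma 3 in $Q_{10}$ eventually gives $\|f_i\|_{1,\alpha}\le C_\sigma\eta$ on $[\sigma,\frac32]\times B$, for each $\sigma>0$. Using this at $\rho=1$, together with (3) and (1), we obtain $|\xi|+|f_i|\le C\eta$.

Pass to a subsequence such that $f_i/\eta\to v_i$, together with spatial gradients, uniformly on each $[\sigma,\frac32]\times B$. By (3) at $\rho=\sigma$ and (1), letting $\sigma\to0$, the sequence $\xi/\eta$ is uniformly Cauchy. Its limit $\zeta$ satisfies $\zeta(0,0)=0$ and
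$$|v_i|\le C,\qquad|v_i-N_i\zeta|\le C\rho^{3/4},\qquad|\nabla v_i|\le C\rho^{-1/4}. \tag{5}$$
In particular, $v_i$ extends continuously to $\rho=0$, with boundary value $N_i\zeta$.

**Step 2: the limit equation.** For $\phi\ge0$ smooth and compactly supported in space and time, (A4) and $-|h|^2-h\cdot u^\perp\le|u|^2/4$ give
$$\int\big(\partial_t\phi-\operatorname{tr}_T\nabla^2\phi\big)\,dm\ge-C_\phi\int(|u|+|u|^2)\,dm=-o(\eta). \tag{6}$$
Here $T$ is the tangent plane of $V_t$.

Let $\psi_1,\psi_2,\psi_3\ge0$ be smooth and compactly supported in $\{0\le\rho<1,\ |y|<1,\ -1<t<0\}$. Assume that for small $\rho$ they all equal one function $\psi_0(y,t)$, and extend them by $\psi_0$ to $\rho<0$.

There is a smooth $\Psi\ge0$, compactly supported in $\{|x|<1,\ |y|<1,\ -1<t<0\}$, that equals $\psi_i(x\cdot w_i,y,t)$ near $\mathbf H_i$ for each $i$. For $a\in\mathbf S^\perp$ with $|a|\le1$, we use
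$$\phi=(1+a\cdot x)\Psi .$$

Let $\Delta$ be the Laplacian in $(\rho,y)$, and put $\gamma_i=(\partial_t-\Delta)[(1+\rho\,a\cdot w_i)\psi_i]$. Near $\mathbf H_i$ we have $\phi=(1+\rho\,a\cdot w_i+a\cdot N_iX)\psi_i$. So on the $i$-th graph, the integrand of (6) times the area element equals
$$\gamma_i+(a\cdot f_i)(\partial_t-\Delta)\psi_i-2\nabla(a\cdot f_i)\cdot\nabla\psi_i+O(|\nabla f_i|^2).$$
Integrating first over $\{\rho>0\}$ and then correcting the lower endpoint gives
$$\int_{W_i}\gamma_i=(a\cdot w_i)\int_B\psi_0-\int_B(\xi\cdot w_i)(\partial_t-\Delta)\psi_0+O(\eta^2).$$
Since $\sum w_i=0$, the sum of these three integrals is $O(\eta^2)$.

Divide (6) by $\eta$ and pass to the limit. The remainder is negligible by (4), and (3) makes $\nabla f_i/\eta$ uniformly integrable. We obtain
$$\sum_i\int_{\rho>0}(a\cdot v_i)(\partial_t-\Delta)\psi_i-2\nabla(a\cdot v_i)\cdot\nabla\psi_i\ \ge0 .$$
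Replacing $a$ by $-a$ gives equality. Since $\partial_\rho\psi_i=0$ near $\rho=0$, integration by parts yields
$$\sum_i\int_{\rho>0}v_i\,(\partial_t+\Delta)\psi_i=0. \tag{7}$$
By taking differences, we may drop the sign condition on the $\psi_i$.

**Step 3: the limit is smooth up to the spine.** Taking $\psi_0=0$ in (7) shows that each $v_i$ solves the heat equation for $0<\rho<1$. By (1), the map $\Lambda=\sum N_i$ is invertible on $\mathbf S^\perp$. Put $\bar v=\Lambda^{-1}\sum v_i$, so that $\bar v=\zeta$ on $\rho=0$.

Taking all $\psi_i$ equal gives $\int_{\rho>0}\bar v(\partial_t+\Delta)\psi=0$ whenever $\psi$ is independent of $\rho$ near $0$. This extends to every test function $\psi$ that is even in $\rho$. Indeed, $\psi-\psi|_{\rho=0}=O(\rho^2)$, so cutting off this difference near $\rho=0$ keeps second derivatives bounded, and dominated convergence applies. Hence the even extension of $\bar v$ solves the heat equation.

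The function $v_i-N_i\bar v$ is continuous and vanishes on $\rho=0$. So its odd extension also solves the heat equation. By (5) and interior estimates, $v_i$ and $\zeta$ have universally bounded derivatives on $\{0\le\rho\le\frac34,\ |y|\le\frac34,\ -\frac12\le t\le0\}$.

Put $L=\nabla_y\zeta(0)$ and $b_i=\partial_\rho v_i(0)\in\mathbf P_i^\perp$. Since $\bar v$ is even, $\sum b_i=0$.

**Step 4: the new junction.** Since $\sum b_i=0$, the rule $Aw_i=b_i$ defines a linear map on the plane spanned by the $w_i$. The quadratic form $Aw\cdot w$ vanishes on three distinct lines of this plane, so it vanishes identically. Thus $A$ extends to a skew-symmetric map of $\mathbf S^\perp$ with $\|A\|\le C$. Define the skew-symmetric map
$$K(x+y)=Ax+Ly-L^{\mathsf T}x,\qquad\text{and put}\quad\mathbf Y'=e^{\eta K}\mathbf C .$$
Then $|\mathbf Y'-\mathbf C|\le C\eta$.

By Step 1 and Taylor's theorem, every $(X,t)\in\mathcal M\cap Q_{10\theta}$ satisfies, for some $i$ and some $0\le d\le11\theta$,
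$$\begin{aligned}X&=y+dw_i+\eta\big[\zeta(y,t)+v_i(d,y,t)-v_i(0,y,t)\big]+o(\eta)\\&=y+dw_i+\eta(Ly+db_i)+O(\theta^2\eta)+o(\eta).\end{aligned}$$
Here we take $d=0$ on the remainder. The error $o(\eta)$ is uniform: use uniform convergence for $d\ge\sigma$, and use (3) and (5) for $d<\sigma$. Therefore
$$e^{-\eta K}X=(y+\eta d\,L^{\mathsf T}w_i)+dw_i+O(\theta^2\eta)+o(\eta).$$
The first two terms sum to a point of $\mathbf H_i$. Hence eventually $e(0,10\theta,\mathbf Y')\le C\theta\eta$. ∎

## 5. The $L^2$ excess controls the Hölder excess

Proposition 8 controls small scales by larger ones. The next lemma controls a given scale by smaller ones and the $L^2$ excess.

**Lemma 9.** *Suppose that a flow is $\delta_1$-flat in $Q_{4r}(z)$. For every junction $\mathbf Y$, every $a\in\mathbb R^n$ and every $\sigma\in(0,\frac12]$,*
$$e(z,r,\mathbf Y)\le C\sigma\sup_{z'\in\Sigma\cap Q_{2r}(z)}e(z',\sigma r,\mathbf Y)+C_\sigma\big(\mu_{z,4r}(a+\mathbf Y)+\|u\|_{z,4r}\big).$$

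*Proof.* Normalize so that $z=0$, $r=1$, $\mathbf Y=\mathbf C$ and $a\in\mathbf S^\perp$. Let $b=\sigma\sup_{z'} e(z',\sigma,\mathbf C)$, and let $F=\mu_{0,4}(a+\mathbf C)+\|u\|_{0,4}$. Since $e\le1$, we may assume that $F$ is as small as we wish in terms of $\sigma$.

By (2) and Lemma 5, $|a|\le1/50$, and Lemmas 3 and 4 apply in $Q_2(a,0)$ with parameter $\sigma/20$. So outside the tube $\{|x-a|<\sigma/10\}$, the set $\mathcal M\cap Q_{3/2}$ lies on three regular sheets within $C_\sigma F\le\sigma/10$ of $a+\mathbf C$. Inside the tube, the slice over each $(y,t)\in Q_1$ contains a point $z'=(\xi+y,t)\in\Sigma$.

For any such $z'$, consider the point of the $i$-th sheet over $(a+y+\frac\sigma2w_i,t)$. It lies in $Q_\sigma(z')$, so it is within $b$ of $\xi+\mathbf C$. By (1), $|N_i(\xi-a)|\le b+C_\sigma F$ for each $i$. Hence
$$|\xi-a|\le C(b+C_\sigma F).$$
Taking $z'=0$ gives the same bound for $|a|$.

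Every point of $\mathcal M\cap Q_1$ either lies on a sheet, or lies in one of the cylinders $Q_\sigma(z')$ and is within $b$ of $\xi+\mathbf C$. In both cases it is within $C(b+C_\sigma F)$ of $\mathbf C$. ∎

**Proposition 10.** *There is $\delta_2>0$ such that, if a flow is $\delta_2$-flat in $Q_r(z)$, then for every junction $\mathbf Y$ and every $a\in\mathbb R^n$,*
$$H(z,r/5,\mathbf Y)\le C\big(\mu_{z,r}(a+\mathbf Y)+\|u\|_{z,r}\big).$$

*Proof.* Normalize so that the cylinder is $Q_1$, and omit $\mathbf Y$ from $e$ and $H$. Put $F=\mu(a+\mathbf Y)+\|u\|$, $\kappa=(k+4)/2$ and $D(z)=1-|z|$. Define
$$M=\sup\Big\{D(z)^\kappa\Big(\frac s{D(z)}\Big)^{1/4}e(z,s):\ z\in\Sigma\cap Q_1,\ 0<s\le\frac{D(z)}4\Big\}.$$
Then $M\le1$ and $H(0,1/5)\le CM$. So it suffices to show that $M\le\frac12M+CF$.

Fix $z$ and $s$ as in the supremum, and write $D=D(z)$. By the definition of $M$,
$$e(z',s')\le2^\kappa MD^{-\kappa}(D/s')^{1/4}\qquad\text{for }z'\in\Sigma\cap Q_{D/2}(z),\ s'\le D/8. \tag{8}$$
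Fix $\theta\le1/20$ with $2^{\kappa+1}C_0\theta^{1/4}\le\frac12$. Let $\delta_2$ be the smaller of $\delta_1$ and the constant $\delta$ of Proposition 8 for this $\theta$.

*Case $s\le\theta D/8$.* Proposition 8 in $Q_{s/\theta}(z)$ and the Lipschitz dependence of $e$ on the junction give $e(z,s)\le2C_0H(z,s/\theta)+CF$. By (8),
$$D^\kappa(s/D)^{1/4}e(z,s)\le2^{\kappa+1}C_0\theta^{1/4}M+CF\le\tfrac12M+CF.$$

*Case $\theta D/8<s\le D/4$.* Here $\mu_{z,4s}(a+\mathbf Y)\le CD^{-\kappa}F$. Lemma 9 and (8) give
$$D^\kappa(s/D)^{1/4}e(z,s)\le C\sigma^{3/4}M+C_\sigma F.$$
Choose $\sigma$ with $C\sigma^{3/4}\le\frac12$. ∎

## 6. Proof of Theorem 1

Put $r_0=1/125$. We use Proposition 6 with $\delta$ small enough for all the steps below.

**Step 1: decay.** Let $z=(X,t)\in\Sigma\cap Q_{4/5}$. Proposition 10 gives $e(z,r_0,\mathbf C)\le CE$.

For $r\le r_0$ and any junction $\mathbf Y$, (A2) gives $\mu_{z,r}(X+\mathbf Y)\le Ce(z,r,\mathbf Y)$. So Propositions 10 and 8 provide a junction $\mathbf Y'$ with
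$$e(z,\theta r/5,\mathbf Y')\le C_1\theta\,e(z,r,\mathbf Y)+C_\theta Er^\alpha,\qquad|\mathbf Y'-\mathbf Y|\le C_\theta\big(e(z,r,\mathbf Y)+Er^\alpha\big).$$
The constant $C_1$ is independent of $\theta$. Since $\alpha<1$, we can fix $\theta$ with $C_1\theta\le\frac12(\theta/5)^\alpha$.

Iterate from $\mathbf Y_0=\mathbf C$ along the radii $r_j=(\theta/5)^jr_0$. This gives $e(z,r_j,\mathbf Y_j)+|\mathbf Y_{j+1}-\mathbf Y_j|\le CEr_j^\alpha$. Hence the $\mathbf Y_j$ converge to a junction $\mathbf Y_z=O_z\mathbf C$, and
$$\|O_z-I\|\le CE,\qquad e(z,r,\mathbf Y_z)\le CEr^\alpha,\qquad e(z,r,\mathbf C)\le CE\qquad(0<r\le r_0). \tag{9}$$
By Lemma 7(a), the flow is $CEr^\alpha$-close to $\mathbf Y_z$ in $Q_r(z)$. By (F3) and $\frac32\le\Theta(z)\le\frac74$, the unique backward tangent flow at $z$ is $\mathbf Y_z$ with unit density.

**Step 2: the graphs.** Apply Lemmas 3 and 4 in $Q_{9/10}$ with $\sigma=r_0/100$. Outside $\{|x|<\sigma\}$, the set $\mathcal M\cap Q_{4/5}$ lies on three *outer* graphs with $C^{1,\alpha}$ norm at most $CE$. Over each $(y,t)\in Q_{3/4}$ there is a point
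$$z(y,t)=(\xi(y,t)+y,t)\in\Sigma,\qquad|\xi|<\sigma .$$
The point of the $i$-th outer graph over $(\frac{r_0}2w_i+y,t)$ is within $CE$ of both $\mathbf C$ and $\xi+\mathbf C$. So $|\xi|\le CE$, by (1).

By (9), Lemma 7(b) applies at $z(y,t)$ with $r=r_0$ and $s_0=0$. Thus $z(y,t)$ is the only nonregular point of $\mathcal M\cap Q_{4/5}$ in its slice. The three arcs extend the outer graphs to functions $f_i$ defined for $\rho>\xi\cdot w_i$. The two definitions agree on the overlap, by the uniqueness in Lemma 7(b). The graphs of $\xi$ and the $f_i$ make up $\mathcal M$ in $U_{1/2}\times[-\frac12,0]$.

By Lemma 2(a) and left-continuity, $\|V_t\|=\mathcal H^k$ on the graphs of the $f_i(\cdot,t)$ for every $t$. Their closures contain $\operatorname{graph}\xi(\cdot,t)$, so $\operatorname{spt}\|V_t\|=\mathcal M_t$ in $U_{1/2}$. This set is a $C^1$ manifold at regular points. At a point $z\in\Sigma$ its tangent cone is $\mathbf Y_z$, which is not a plane. This proves the two set identities.

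**Step 3: the estimate for $\xi$.** Let $z=(X,t)$ and $z'=(X',t')$ lie on the graph of $\xi$, with $t'\le t$. Put $s=|z-z'|$. We claim that
$$|\mathbf Y_z-\mathbf Y_{z'}|\le CEs^\alpha,\qquad\operatorname{dist}(X'-X,O_z\mathbf S)\le CEs^{1+\alpha}. \tag{10}$$
For $s\le r_0/3$, this follows from (9) and Lemma 5 in $Q_s(z')\subset Q_{3s}(z)$. For larger $s$, it follows from $|\xi|+\|O_z-I\|\le CE$.

Write $O_z\mathbf S$ as the graph of a linear map $J_z:\mathbf S\to\mathbf S^\perp$. Then $|J_z|\le CE$, and (10) gives
$$|J_z-J_{z'}|\le CEs^\alpha,\qquad|\xi(y',t')-\xi(y,t)-J_z(y'-y)|\le CEs^{1+\alpha}.$$
For small $E$, this implies $s\le2|\pi(z)-\pi(z')|$. Hence $\nabla\xi=J_z$ and $\|\xi\|_{1,\alpha}\le CE$.

**Step 4: the estimate for $f_i$.** Step 2 and Lemma 7(b) give $|f_i|+|\nabla f_i|\le CE$. For $\omega=(\rho w_i+y,t)\in\Omega_i$, put $z=z(y,t)=(X,t)$ and $d=\rho-\xi(y,t)\cdot w_i$. Let $L_z:\mathbf P_i\to\mathbf P_i^\perp$ be the affine map whose graph is $X+O_z\mathbf P_i$.

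Suppose that $d\le r_0/10$. Lemma 3 in $Q_{4d}(z)$ represents the sheet over $X+O_z\mathbf P_i$ with scale-invariant norm at most $CEd^\alpha$. Rewrite it as a graph over $\mathbf P_i$, using the inverse function theorem. On $Q_{d/4}(\omega)$ the resulting function is $f_i$, by Step 3 and the uniqueness in Lemma 7(b). Thus both Hölder seminorms of $f_i$ on $Q_{d/4}(\omega)$ are at most $CE$, and
$$|f_i-L_z|(\omega)\le CEd^{1+\alpha},\qquad|\nabla f_i(\omega)-\nabla L_z|\le CEd^\alpha. \tag{11}$$

Now take $\omega,\omega'\in\Omega_i$ with $t'\le t$, and put $s=|\omega-\omega'|$. The Hölder quotients are bounded by $CE$ in each of the following cases, taken in order.

- If $s\ge r_0/100$, use the sup bounds.
- If $d\ge r_0/10$, use the outer graph.
- If $s<d/4$, use the estimate on $Q_{d/4}(\omega)$.

In the remaining case, $d,d'\le6s<r_0/10$ and $|z-z'|\le2s$. By (10), $|\nabla L_z-\nabla L_{z'}|\le CEs^\alpha$, and $|L_z-L_{z'}|\le CEs^{1+\alpha}$ at $\omega'$. Together with (11), this gives
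$$|\nabla f_i(\omega)-\nabla f_i(\omega')|\le CEs^\alpha .$$
When $\omega$ and $\omega'$ differ only in time, it also gives $|f_i(\omega)-f_i(\omega')|\le CEs^{1+\alpha}$. Hence $\|f_i\|_{1,\alpha}\le CE$. ∎

## References

[B] K. Brakke, *The Motion of a Surface by Its Mean Curvature*, Princeton University Press, 1978.

[DGS] G. De Philippis, C. Gasparetto, F. Schulze, *A short proof of Allard's and Brakke's regularity theorems*, arXiv:2306.02490.

[F] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[H] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).

[I] T. Ilmanen, *Elliptic regularization and partial regularity for motion by mean curvature*, Mem. Amer. Math. Soc. 108 (1994).

[KT] K. Kasai, Y. Tonegawa, *A general regularity theory for weak mean curvature flow*, Calc. Var. PDE 50 (2014).

[S1] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).

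[S2] L. Simon, *Schauder estimates by scaling*, Calc. Var. PDE 5 (1997).

[ST] S. Stuvard, Y. Tonegawa, *The epsilon-regularity theorem for Brakke flows near triple junctions*, arXiv:2510.02969.

[ST0] S. Stuvard, Y. Tonegawa, *End-time regularity theorem for Brakke flows*, Math. Ann. 390 (2024); arXiv:2212.07727.

[SW] F. Schulze, B. White, *A local regularity theorem for mean curvature flow with triple edges*, J. Reine Angew. Math. 758 (2020).

[Ta] J. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).

[To] Y. Tonegawa, *Brakke's Mean Curvature Flow: An Introduction*, Springer, 2019.

[TW] Y. Tonegawa, N. Wickramasekera, *The blow up method for Brakke flows: networks near triple junctions*, Arch. Ration. Mech. Anal. 221 (2016).

[W1] B. White, *Stratification of minimal surfaces, mean curvature flows, and harmonic maps*, J. Reine Angew. Math. 488 (1997).

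[W2] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).
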